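\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathsf{F}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\tors}{\operatorname{tors}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\widehat{\operatorname{vol}}}
\newcommand{\lle}{\preccurlyeq}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Toward The Truth About Torsion: The Exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a degree $d$ number field. The bounds of \cite{Me96} and \cite{Pa99} on the order of a rational torsion point of $E$ grow at least exponentially with $d$, whereas the truth is expected to be $d^{1+o(1)}$. We prove unconditionally that this order is $O_\epsilon(d^{4/3+\epsilon})$. The same bound holds for the size of the full torsion subgroup for all odd $d$ and for almost all $d$.
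\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Torsion as a function of the degree}
As $E_{/F}$ ranges over all elliptic curves over all number fields of degree $d$, let $T(d)$ be the largest size of $E(F)[\tors]$ and let $\Exp(d)$ be the largest order of one of its points. Both are finite, by Merel's theorem \cite{Me96}; see \cite{Ya26} for a new proof. For points of prime order the best bound has been Oesterl\'e's $(1+3^{d/2})^2$ \cite{DKSS23}, and Parent \cite{Pa99} gave an exponential bound for prime powers.

Much more is expected. Hindry and Silverman \cite{HS99} proved the bound $O(d\log d)$ for curves with integral $j$-invariant. For curves with complex multiplication, Clark and Pollack \cite{CP17} showed that the upper order of the size of the torsion subgroup is exactly $\frac{e^\gamma\pi}{\sqrt3}d\log\log d$. Polynomial bounds are known when $j\in\Q$ \cite{CP18,Bo26} and are conjectured in general \cite[Conj. 1]{CCS13}. Derickx and Stoll \cite{DS25} obtain a linear bound for prime orders from conjectures on the analytic ranks of newforms.

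Our main result makes no assumption on the curve or the field.

\begin{thm}\label{MAIN}
Let $\epsilon>0$. If $[F:\Q]=d$ and $E(F)[\tors]\cong\Z/M\Z\times\Z/N\Z$ with $M\mid N$, then $MN^3\ll_\epsilon d^{4+\epsilon}$. In particular,
\[\Exp(d)\ll_\epsilon d^{4/3+\epsilon}.\]
\end{thm}
\noindent
Thus every noncuspidal point of $X_1(N)$ has degree $\gg_\epsilon N^{3/4-\epsilon}$. CM curves show that $4/3$ cannot be replaced by a number less than $1$.

\begin{thm}\label{GROUP}
We have $T(d)\ll_\epsilon d^{4/3+\epsilon}$ for all odd $d$, and for all $d$ outside a set of density zero. For every $d$ we have $T(d)\ll_\epsilon d^{2+\epsilon}$.
\end{thm}
\begin{proof}
Theorem \ref{MAIN} gives $MN\ll M^{2/3}d^{4/3+\epsilon}$, and the Weil pairing gives $\varphi(M)\mid d$. So $M\ll d^{1+\epsilon}$, and $M\le2$ if $d$ is odd. By \cite{EW80}, the $d$ divisible by $\ell-1$ for some prime $\ell>y$ have upper density tending to $0$ as $y\to\infty$. So do the $d$ divisible by the $y$th power of a prime. For the remaining $d$, the integer $M$ is bounded in terms of $y$. Hence $M\le\log d$ outside a set of density zero.
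\end{proof}

Theorem \ref{MAIN} will be deduced in \S1.4 from three results on heights. Throughout, $U\lle V$ means that $U\le C_\epsilon N^\epsilon V$ for every $\epsilon>0$. Constants may depend on a fixed $\delta>0$, and outside \S2 we assume that $N$ is large in terms of $\delta$. We put $\ee(z)=e^{2\pi iz}$ and write $\tau$ for the divisor function and $h$ for the absolute logarithmic Weil height.

\subsection{The height of the curve}
\begin{thm}\label{HEIGHT}
There is $c>0$ with the following property. In the setting of Theorem \ref{MAIN}, if $N\ge2$ and $d\log N\le cMN$, then
\[h(j(E))\gg\frac{MN^2}{d\,\tau(N)}.\]
\end{thm}
\noindent
The proof is in \S2.

\subsection{The height of the trace}
The following notation is used from here on. Let $4\mid N$, let $H\subset(\Z/N\Z)^\times$ be a subgroup of index $r$ containing $-1$, and let $X=X_1(N)/H$. We use the model over $\Q$ coming from pairs $(E,P)$. There are no elliptic points, and $r\le N/4$. If $g$ is the genus of $X$ and $\nu$ is the degree of $j$ on $X$, then
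\[rN\le\nu\lle rN,\qquad g\sim\nu/12.\]
Put $R=\min(r,N/r)$. Embed $X$ in its Jacobian $J$ using a rational cusp. Let $\langle\,,\rangle$ be the N\'eron--Tate pairing on $J(\overline\Q)\otimes\R$, normalized to be minus the Arakelov pairing, and let $|\cdot|$ be its norm. Cusps have norm $0$, by the Manin--Drinfeld theorem.

Let $D$ be a noncuspidal Galois orbit of $n$ points of $X$, \emph{whose $r$ translates by diamond operators are distinct}. We regard $D$ also as a divisor, and we let $h$ be the height of the $j$-invariants of its points. Orthogonal points would give $|D|^2\asymp nh$. The next theorem forces cancellation when $n$ is small, and the one after it limits the cancellation.

\begin{thm}\label{UPPER}
If $r\ge N^\delta$, then $|D|^2\lle\dfrac{n^2}{r}(h+NR)$.
\end{thm}

\begin{thm}\label{LOWER}
Suppose that $n\le rN^{-\delta}$ and $h\ge N^{1+\delta}$. If $|D|^2\le\theta nh$ with $n/r\le\theta\le1/100$, then $h\lle Nn\theta^2$.
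\end{thm}
\noindent
Both rest on an ampleness criterion (\S3) and a height inequality (\S4) on $X\times X$. They are proved in \S5 and \S6.

\subsection{Proof of Theorem \ref{MAIN}}
Adjoining a point of order $4$ multiplies $d$ by at most $12$, so we may assume $4\mid N$. Put $\eta=d/N$. It suffices to obtain a contradiction for large $N$ from
\[N\eta^4/M\le N^{-8\delta}.\]
This implies $\eta\le N^{-2\delta}$. A point of order $N$ gives a Galois orbit on $X_1(N)$. Let $H$ be its stabilizer in $(\Z/N\Z)^\times$, and let $D$ be its image on $X$. The translates of $D$ are distinct and $n\#H\le2d$, so $n\lle r\eta$. Theorem \ref{HEIGHT} gives $MN/\eta\lle h$. In particular $n\le rN^{-\delta}$ and $h\ge N^{1+\delta}$.

By Theorem \ref{UPPER} we have $|D|^2\le\theta nh$ for some $\theta\ge n/r$ with
\[\theta\lle\eta+R\eta^2/M.\]
Since $R\le\sqrt N$, we have $\theta=o(1)$, and Theorem \ref{LOWER} gives $M/\eta\lle r\eta\theta^2$. As $r\le N$ and $rR^2\le N^{3/2}$, we conclude that
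\[1\lle N\eta^4/M+(N\eta^4/M)^{3/2}\le2N^{-8\delta},\]
which is absurd. \qed

\subsection{Complements}
In \S7.1 we identify the earlier ideas on which the proof draws. In \S7.2 we explain why it stops short of the exponent $1$.

\section{Proof of Theorem \ref{HEIGHT}}
\noindent
Put $\mathcal T=E(F)[\tors]$. For a place $v$ of $F$ let $n_v$ be the local degree. If $v\mid\infty$ or $|j|_v>1$, uniformize $E$ as $\overline{F_v}^\times/q^\Z$, with $|q|\le e^{-\pi\sqrt3}$ in the archimedean case. Put $\ell_v=-\log|q|_v$, and let $\alpha_v\colon\mathcal T\to\R/\Z$ be the character $u\mapsto\log|u|_v/\log|q|_v$. At the other places put $\ell_v=0$ and $\alpha_v=0$. By \cite[Ch. VI]{Si94}, the N\'eron local height is
\[\lambda_v=\ell_v\sum_{k\ne0}\frac{\ee(k\alpha_v)}{4\pi^2k^2}+i_v,\]
with $i_v$ as described below, and $\sum_vn_v\lambda_v=0$ on $\mathcal T\setminus\{0\}$. We claim that for every character $\chi\colon\mathcal T\to\R/\Z$,
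\begin{equation}\label{PD}
\sum_vn_v\sum_{P\in\mathcal T\setminus\{0\}}i_v(P)\ee(-\chi(P))\ge-O(d\log N).
\end{equation}
For finite $v$ we have $i_v=-\log|z|_v$ on the formal group of a semistable model, and $i_v=0$ elsewhere. Thus $i_v\le-\log|N|_v$ on $\mathcal T\setminus\{0\}$. Setting $i_v(0)=-\log|N|_v$ makes $i_v$ a nonnegative combination of indicator functions of subgroups, hence positive definite. For infinite $v$, with $u=\ee(z)$ and $q=\ee(z_0)$, we have
\[i_v=\sum_{k\ge1}\frac1k\sum_{m\in\Z}\cos\big(2\pi k\Re(z+mz_0)\big)e^{-2\pi k|\Im(z+mz_0)|}.\]
Each inner sum is positive definite. Inserting the factor $(1-N^{-3})^k$ changes the values at nonzero $N$-torsion points by $O(N^{-2})$ and gives the value $O(\log N)$ at $0$. This proves \eqref{PD}.

Put $L=\sum_vn_v\ell_v$. Taking the Fourier coefficient of $\sum_v n_v\lambda_v$ at $\chi$, we find
\[MN\sum_{v:\,\alpha_v=\chi}n_v\ell_v\ll L+d\log N.\]
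Take $\chi=\alpha_v$ with $v$ infinite. For small $c$ this gives $L\gg MN\gg d\log N$. So each $\chi$ accounts for $O(L/MN)$ of $L$, and there are $\gg MN$ distinct characters $\alpha_v$. At most $d$ of them come from infinite places. At most $\tau(N)Mx$ characters of $\mathcal T$ have order $\le x$. Hence there are $\gg MN$ finite places at which $\alpha_v$ has order $\gg N/\tau(N)$. At these places $E$ is a Tate curve over an extension of degree at most $2$, so the order of $\alpha_v$ divides $2\operatorname{ord}_v(j)$. Therefore $d\,h(j)\gg MN^2/\tau(N)$. \qed

\section{Correspondences of small degree}
\noindent
Let $S$ be the space of holomorphic differentials on $X(\C)$, with inner product $(f,f')=\frac{i}{2\pi}\int f\wedge\overline{f'}$. We have $S=\bigoplus S_f$, where $f$ runs over newforms of level dividing $N$ and $S_f$ is spanned by pullbacks $f(kz)$. The algebra $\EE=\End_\Q(J)\otimes\R$ acts faithfully on $S$ and is closed under adjoints. It preserves each $S_f$, because distinct newforms have distinct irreducible Galois representations. So the diamond operators and the $T_m$ with $(m,N)=1$ are central in $\EE$. Put $\|t\|^2=\tr(t^*t)$, the trace being taken on $S$.

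A \textbf{correspondence} is an effective divisor $C$ on $X\times X$, \emph{defined over $\Q$}, that contains no fiber. It acts on $S$ by pullback, and $\deg C$ denotes the larger of its two degrees. It is \textbf{modular} if its geometric components come from elements of $\mathrm{GL}_2(\Q)^+$. The generic elliptic curve over $\Q(j)$ has full Galois image, so modular correspondences are sums of adelic Hecke correspondences. In particular they commute, as correspondences, with the diamond operators and with the $T_m$ for $(m,N)=1$.

\begin{lemma}\label{RIGID}
There is $c>0$ such that every correspondence with $\deg C\le cg/\log N$ is modular.
\end{lemma}
\begin{proof}
Choose a prime $\ell\nmid N$ with $\ell\ll\log N$. For any $P,Q\in X$, the effective divisors $CT_\ell P+T_\ell CQ$ and $T_\ell CP+CT_\ell Q$ are linearly equivalent. The gonality of $X$ is $\gg g$ \cite{Ab96}, so for small $c$ they are equal. Thus $CT_\ell P-T_\ell CP$ is independent of $P$. As there are no fibers, $CT_\ell=T_\ell C$.

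Noncuspidal points have infinite orbits under $T_\ell$ and under its transpose. The finite set $C(\text{cusps})$ is $T_\ell$-stable, so it consists of cusps. The same holds for the transpose of $C$. Let $\mathcal B$ be the finite set of noncuspidal points at which the multivalued map $C$ is branched. Since $T_\ell$ is \'etale away from the cusps, $T_\ell C$ is branched at $P$ iff $P\in\mathcal B$, and $CT_\ell$ is branched at $P$ iff $T_\ell P$ meets $\mathcal B$. So $\mathcal B$ is stable under the transpose of $T_\ell$, hence empty. Again the same holds for the transpose of $C$. Each component of $C$ therefore lifts to an automorphism of the upper half plane that commensurates $\mathrm{SL}_2(\Z)$, and these come from $\mathrm{GL}_2(\Q)^+$.
\end{proof}

\begin{lemma}\label{FIXED}
If $C$ is modular, does not contain the diagonal $\Delta$, and has $\deg C\le g$, then $|\tr C|\lle N\deg C$.
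\end{lemma}
\begin{proof}
Pulling back to $X_1(N)$ multiplies trace and degree by $\#H/2$. So we may assume that $X=X_1(N)$, that $\deg C\le N^2$, and that $C$ is irreducible over $\Q$. By the Lefschetz formula it suffices to bound $C\cdot\Delta$. There are at most $N\tau(N)$ cusps. The branches of $C$ there have the form $q_2^a=\zeta q_1^b$, so each cusp contributes at most $\deg C$.

Away from the cusps, $C$ parametrizes tuples $(E,P,E',P',\alpha)$ with a fixed configuration on Tate modules, where $\alpha\colon E\to E'$ is cyclic of degree $m$, say. Let $N_0$ be the order of the Weil pairing $e_N(\alpha P,P')$, and put $N_1=N/N_0$. Choose bases in which $\alpha=\operatorname{diag}(1,m)$, $P=(x,y)$ and $P'=(x',y')$. The compatible endomorphisms of the two Tate modules are the pairs
\[\begin{pmatrix}a&mb\\c&e\end{pmatrix},\quad\begin{pmatrix}a&b\\mc&e\end{pmatrix}.\]
Under them $(P,P')$ generates $\langle(x,x'),(my,y')\rangle\oplus\langle(x,mx'),(y,y')\rangle$. Each summand has order $NN_0$, because $xy'-mx'y$ has additive order $N_0$ modulo $N$. So the orbit of $(P,P')$ under the invertible pairs has at least $\varphi(N)^2N_0^2$ elements. A generic $E$ has at least $m$ cyclic $m$-isogenies, so counting points above it gives $mN_0^2\lle\deg C$.

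There are $a,a'$ modulo $N_1$, determined by $C$ up to a common sign, such that $\alpha N_0P=aN_0P'$ and $\hat\alpha N_0P'=a'N_0P$. A branch of $C$ meeting $\Delta$ away from the cusps does so transversally. It gives a triple $(E,P,\alpha)$ with $\alpha\in\End(E)\setminus\Z$ of norm $m$ and trace $\equiv\pm(a+a')\pmod{N_1}$. There are $O(1+\sqrt m/N_1)$ possible traces. By the class number bound, each occurs for $\lle\sqrt m$ pairs $(E,\alpha)$. An integer dividing $\alpha\mp a$ in $\End(E)$ is at most $2\sqrt m$, so each pair admits $O(\sqrt mN_1N_0^2)$ points $P$. The total is $\lle mN_0^2(N_1+\sqrt m)\lle N\deg C$.
\end{proof}

Let $\FF$ be the sum of the two fiber classes on $X\times X$. For $t\in\EE$ let $[t]$ be the class of the pullback of the Poincar\'e bundle by $(t,1)$, normalized by $[1]=\FF-\Delta$. It has degree $0$ on fibers, and $[t]\cdot C=2\tr(tC)$ up to transposing $C$.

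\begin{prop}\label{AMPLE}
Let $t\in\EE$ and $A>\|t\|$. Suppose that $\tr(tC)\ge-A\deg C$ for all modular $C$ with $\deg C\le g$. Then $c_1A(\log N)\FF+[t]$ is ample, for an absolute constant $c_1$.
\end{prop}
\begin{proof}
Since $\FF$ is ample, it suffices to prove nefness. The class is defined over $\Q$, so we may test it on a $\Q$-irreducible correspondence $C$. If $\deg C\le cg/\log N$, use Lemma \ref{RIGID}. Otherwise, adjunction on the components of $C$ gives $C^2\ge-4g\deg C$, while $C^2\le2(\deg C)^2-2\|C\|^2$. Hence
\[\|C\|^2\le(\deg C)^2+2g\deg C\ll(\deg C)^2\log N,\]
and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{A height inequality on $X\times X$}

\subsection{Green functions}
For a place $v$ of $\Q$, let $\mu_v$ be $1/\nu$ times the pullback by $j$ of Haar measure on the unit circle ($v=\infty$) or of the Dirac mass at the Gauss point ($v$ finite). Let $G_v(P,Q)$ be the Green function of $\mu_v$ on $X^{\rm an}_{\C_v}$, with pole $+\infty$ on the diagonal and mean zero. Then
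\begin{equation}\label{NORM}
\sum_{P\in j^*a}G_v(P,Q)=\log^+|a|_v+\log^+|j(Q)|_v-\log|a-j(Q)|_v.
\end{equation}
Put $B_\infty=\log N$, and $B_v=-\log|N|_v$ for finite $v$. Thus $\sum_vB_v=2\log N$.

\begin{lemma}\label{GREEN}
We have $G_v\ge-O(B_v/\nu)$.
\end{lemma}
\begin{proof}
Let $v=\infty$. Replacing Haar measure by a fixed smooth measure on $1/2<|j|<2$ changes $G_v$ by $O(1/\nu)$. After this change, $w=G_v(P,\cdot)-\min G_v(P,\cdot)$ is nonnegative, vanishes at a point $Q_0$ of the support of $\mu_v$, and has hyperbolic Laplacian at most $O(1/\nu)$. So the heat kernel satisfies $\int p_s(Q_0,\cdot)w\ll s/\nu$. On the support of $\mu_v$, the kernel $p_1$ is bounded by that of level one. Selberg's bound $\lambda_1\ge3/16$ \cite{Se65} then gives $p_s(Q_0,\cdot)\gg1/\nu$ there, for some $s\ll\log N$. Hence $-\min G_v(P,\cdot)=\int w\,d\mu_v\ll(\log N)/\nu$.

Let $v=\ell$ be finite, with $\ell^e\,\|\,N$. By summing over fibers we may replace $X$ by a geometric component of $X(N)$. By the minimum principle it suffices to bound $G_v$ on the support of $\mu_v$. If $e=0$, this is a single point, at which $G_v=0$. Otherwise it consists of $\ell^e+\ell^{e-1}$ points of equal mass. They are indexed by the cyclic subgroups of order $\ell^e$ in the level structure, according to which one is canonical \cite[\S13.7]{KM85}. Fix one of these points $\zeta$, and let $C_k$ be the subgroup of order $\ell^k$ of the corresponding group.

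Let $\phi_k$ be the discriminant of $E/C_k$ divided by that of $E$, for differentials that correspond under the isogeny. At a Tate curve for which $C_k$ meets the roots of unity in a group of order $\ell^i$, the leading term of $\phi_k$ is $\ell^{12i}q^{\ell^{2i-k}-1}$ times a root of unity. The remaining factor is a unit power series. So the modular unit $\phi=\phi_e^\ell/\phi_{e-1}$ has divisor
\[(\ell-1)\big((\ell^e+\ell^{e-1})Z_\zeta-j^*\infty\big),\]
where $Z_\zeta$ is the part of $j^*\infty$ retracting to $\zeta$. Thus on the support of $\mu_v$ we have $-\log|\phi|=(\ell-1)\nu G_v(\zeta,\cdot)+\text{const}$. The same expansions give $0\le-\log|\phi|\le12\ell e\log\ell$ there. Since $G_v(\zeta,\cdot)$ has mean zero, it is at least $-24B_v/\nu$.
\end{proof}

\begin{lemma}\label{DISC}
Each $P\in X(\C_v)$ lies in an open disc $U_P=\{|z_P|<1\}$, with $z_P(P)=0$, such that the following holds. Let $\gamma_P=-\log|z_P|$ on $U_P$ and $\gamma_P=0$ elsewhere, and put $G_v^\circ(P,Q)=G_v(P,Q)-\gamma_P(Q)$. Then
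\[G_v^\circ(P,Q)\ge-O(B_v/\nu),\qquad\sum_{P\in j^*a}G_v^\circ(P,Q)\le O(B_v).\]
Hence every partial sum over a fiber is at most $O(B_v)$. Moreover, on $U_P$ one of $\log^+|j|$ and $\log^+|1/j|$ is $O(1)$, and is $0$ if $v$ is finite.
\end{lemma}
\begin{proof}
We first find a disc $U$ in the $j$-line, containing the chordal disc of radius $e^{-O(B_v)}$ about $a$, whose preimage is a disjoint union of discs. For $v=\infty$ take $U$ from a fixed finite cover by small discs, each containing at most one of $0,1728,\infty$. For finite $v$ and $|a|>1$ take $U=\{|j|>1\}$ and use the Tate curve.

For $|a|\le1$ choose $m\in\{3,4\}$ prime to $v$. Let $U'$ be the disc of radius $|N|_v^2$ about a point of $X(m)$ above $a$, inside its residue disc. The derivative of $[N]$ is $N$ times a unit, so Hensel's lemma trivializes the $N$-torsion of the universal curve over $U'$. The disc $U=j(U')$ has radius at least $|N|_v^{48}$. The components of $j^{-1}U$ are quotients of $U'$ by finite groups, hence discs.

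Let $U_P$ be the component of $j^{-1}U$ containing $P$. On it $G_v^\circ(P,\cdot)$ is harmonic, apart from a term $O(1/\nu)$ due to $\mu_v$ when $v=\infty$. So the first bound follows from Lemma \ref{GREEN}. The sum of the $\gamma_P$ is the pullback of the Green function of $U$ with pole at $a$, so the second follows from \eqref{NORM}.
\end{proof}

\subsection{Metrized line bundles}
We use the adelic line bundles of \cite{Zh95}, written additively, and the induction formula for their intersection numbers \cite{CT09}. Let $x=\nu^{-1}j^*\mathcal O(1)$ with the Weil metric. It is nef, with curvature $\mu_v$ and height function $h(j)/\nu$, and $x^2=0$. Let $x_1,x_2$ be its pullbacks to $X\times X$.

For $t\in\EE$, the canonical metrics on $J$ give a bundle $\bar t$ of class $[t]$ with height function $\langle tP,Q\rangle$, which is flat on all fibers. They also give a nef bundle $\Theta_t$ on $X$, of degree $2\|t\|^2$, with height function $|tP|^2$. Put $\Theta=\Theta_1$. Metrize $\Delta$ and the points of $X$ by $G_v$. The Hodge index theorem of Faltings and Hriljac (see \cite{Zh93}) gives
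\begin{equation}\label{HODGE}
\bar1=x_1+x_2-\bar\Delta,\qquad x_1\cdot\bar t^{\,2}=-x\cdot\Theta_t,\qquad x_2\cdot\bar t^{\,2}=-x\cdot\Theta_{t^*}.
\end{equation}
At a finite place an open disc in $X$ maps into a translate of the formal group of $J$. Consequently $c_1(\Theta_t)_v$ has no mass on open discs, and $\bar t$ has a frame of constant norm on a product of two open discs.

Write differentials as $u=\sum a_l(u)q^l\,dq/q$.

\begin{lemma}\label{RS}
For $u\in S_f$ we have
\[g|a_1(u)|^2\lle\|u\|^2\lle g\sum_{m\mid N}\frac{|a_m(u)|^2}{m^2},\qquad\int\log^+|j|\cdot iu\wedge\bar u\lle\|u\|^2.\]
\end{lemma}
\begin{proof}
Put $Z_f(s)=\sum_{(m,N)=1}|a_m(f)|^2m^{-1-s}$. The bound $|a_m(f)|\le\tau(m)\sqrt m$ gives $Z_f(1+\epsilon)\ll_\epsilon1$. The residue of $Z_f$ at $1$ is $N^{o(1)}$, by \cite{HL94} together with Siegel's theorem in the CM case. By Rankin's formula, $\|u\|^2$ is a constant times $\nu$ times the residue of $\sum|a_m(u)|^2m^{-1-s}$. This gives the first inequality, and also $\|f\|^2\lle g$.

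Write $u=\sum_{k\mid N}c_kf(kz)$. Then $a_m(u)/m$ is the Dirichlet convolution of $c_m$ with $a_m(f)/m$. Inverting it gives $|c_k|\lle\max_{m\mid N}|a_m(u)|/m$, and hence the second inequality.

Finally, unfold the level one Eisenstein series $\mathrm{Eis}(z,s)$ against $iu\wedge\bar u$, expanding $u$ at every cusp in powers of $q^{1/N}$. By the Hecke relations, the result is a fixed gamma factor times $N^sZ_f(s)Z(s)$, where $Z(s)$ is a Dirichlet series over $k\mid N^\infty$ with nonnegative coefficients. So $Z(1+\epsilon)\le Z(1)$. Comparing with the residue at $s=1$ bounds the integral at $s=1+\epsilon$ by $O(N^{2\epsilon}\|u\|^2)$. Now use $\log^+|j|\ll\mathrm{Eis}(z,1+\epsilon)$.
\end{proof}

\begin{lemma}\label{THETA}
\begin{enumerate}
\item[a)] For $t\in\EE$ we have $0\le x\cdot\Theta_t\lle\|t\|^2/g$.
\item[b)] For noncuspidal $P$ we have $h(j(P))/7-|P|^2\lle N$.
\end{enumerate}
\end{lemma}
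\begin{proof}
a) Apply the induction formula to the divisor $j^*\infty$. The cusps have height $0$, and at a finite place $\{|j|>1\}$ is a union of discs. So $\nu\,x\cdot\Theta_t=\int\log^+|j|\,c_1(\Theta_t)_\infty$. This curvature is a sum of forms $iu\wedge\bar u$, with each $u$ in some $S_f$, and has mass $2\|t\|^2$. Apply Lemma \ref{RS}.

b) As there are no elliptic points, the canonical class is cuspidal. So the bundle underlying $\Theta-2gx$ is torsion. Since $\bar P-x$ is flat, we get $\Theta\cdot\bar P=2g\,h(j(P))/\nu+\Theta\cdot x$. On the other hand,
\[\Theta\cdot\bar P=|P|^2+\sum_v\int G_v(P,\cdot)\,c_1(\Theta)_v,\]
with the local terms averaged over conjugates. Sum this over the $r$ diamond translates of $P$, which lie in one fiber of $j$. By Lemma \ref{DISC}, the terms $G_v^\circ$ contribute at most $O(g\log N)$. The terms $\gamma_P$ contribute only at $\infty$. There $c_1(\Theta)$ has mass $2g$, and has density $O((1-|z_P|^2)^{-2})$ on $U_P$ by monotonicity of the Bergman kernel. So each translate contributes $O(\log N)$. Divide by $r$ and use $2g/\nu\to1/6$.
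\end{proof}

\subsection{The inequality}
Let $\hat\chi$ denote the logarithm of the volume of the adelic unit ball of global sections, for the supremum norms.

\begin{lemma}\label{MORSE}
Let $\xi=A(x_1+x_2)+\bar t$, with $A>0$ and $t$ rational, and suppose $A\FF+[t]$ is ample. Then $\hat\chi(k\xi)\ge\xi^3k^3/6-o(k^3)$ as $k\to\infty$ through sufficiently divisible integers.
\end{lemma}
\begin{proof}
The metric of $\xi$ need not be semipositive. We use three standard facts \cite{Yu08,Yu09,Ch10}, given in adelic form in \cite[\S5.2]{YZ}.
\begin{itemize}
\item If $\mathcal P$ is nef, then $\vol(\mathcal P)=\mathcal P^3$.
\item If $\mathcal P$ and $\Xi$ are nef, then $\vol(\mathcal P-\Xi)\ge\mathcal P^3-3\mathcal P^2\Xi$.
\item A big $\mathcal L$ can be written on a birational model as $\mathcal P+Z$, with $\mathcal P$ nef, $Z$ effective and $\mathcal P^3$ arbitrarily close to $\vol(\mathcal L)$.
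\end{itemize}
Let $\Xi$ be the sum of the two pullbacks of $\Theta$. Scale the metric at $\infty$ by adding to $\xi$ a large constant. The resulting bundle $\mathcal L$ dominates a big and nef metrization of the same bundle, and the sections of its large powers are spanned by small ones. Put $\mathcal L_s=\mathcal L+s\Xi$. This is nef for large $s$, since $\bar t+s\Xi$ then comes from a canonically metrized symmetric ample bundle on $J\times J$. Since $\bar t$ is flat on fibers, $c_1(\bar t)_v\,c_1(\Xi)_v=0$. Hence $c_1(\mathcal L_s)_v\,c_1(\Xi)_v\ge0$ for all $s\ge0$.

Write $\mathcal L_s=\mathcal P+Z$ as above, and let $g_{Z,v}\ge0$ be the Green functions of $Z$. Then
\[\mathcal L_s^2\Xi-\mathcal P^2\Xi=Z\mathcal P\Xi+(\mathcal L_s\cdot\Xi)|_{Z_\Q}+\sum_v\int g_{Z,v}\,c_1(\mathcal L_s)_v\,c_1(\Xi)_v,\]
and each term on the right is nonnegative. So $\vol(\mathcal L_{s-\sigma})\ge\vol(\mathcal L_s)-3\sigma\mathcal L_s^2\Xi$ for $0\le\sigma\le s$. Descending from a large $s$ in steps of size $\sigma\to0$ gives $\vol(\mathcal L)\ge\mathcal L^3$. As small sections span, Minkowski's second theorem gives $\hat\chi(k\mathcal L)=\vol(\mathcal L)k^3/6+o(k^3)$. Now remove the constant.
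\end{proof}

\begin{prop}\label{KEY}
Let $D$ be as in \S1.3. Let $t\in\EE$ with $\|t\|\le N^2$, and let $1\le A\le\min(A',\nu)$. Suppose that $A\FF+[t]$ and $A'\FF-[t]$ are ample. Let $0<\rho\le1$ with $\rho rn\le A$. For a suitable absolute constant $c_2$, put
\[W=16n^2Ah/\nu+2\rho n|D|^2+c_2n^2(1+\rho n\log N).\]
\begin{enumerate}
\item[a)] We have $r\rho^2\big({-3}\langle tD,D\rangle-W\big)\lle A'\|t\|^2/g$.
\item[b)] If $t=1$ and $P\in D$, then $r\rho^2\big((3-2\rho)(n|P|^2-|D|^2)-W\big)\lle A'$.
\end{enumerate}
\end{prop}
\begin{proof}
By continuity we may take $t,A,A',\rho$ rational. Put $\xi=2A(x_1+x_2)+\bar t$.

We use the slope inequality \cite[\S4.1]{Bo01} in the following form. Let $\ell_1,\ell_2,\dots$ be maps to metrized lines over a number field, each defined and nonzero on the common kernel in $H^0(k\xi)$ of the earlier ones. Suppose that together they have kernel $0$. The \emph{cost} of $\ell_i$ is the degree of its target plus the sum over all places of the logarithms of its norms, normalized as for absolute heights. Then $\hat\chi(k\xi)$ is at most the total cost plus $O(k^2\log k)$.

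\medskip\noindent
Step 1: We bound $\xi^3$ from below. The points of a fiber of $j$ sum to a torsion point of $J$. So above each pair of roots of unity in the $j$-line there is a point $(P,Q)$ with $\langle tP,Q\rangle\le0$. These points are Zariski dense, and evaluation at them has cost $\le0$. The same applies to $A'(x_1+x_2)-\bar t$, whose cube is therefore $\le0$ by Lemma \ref{MORSE}.

The induction formula at the cusps gives $x_1x_2\bar t=0$, and all triple products involving $x_i^2$ vanish. Put $\kappa=x\cdot(\Theta_t+\Theta_{t^*})$. By \eqref{HODGE} we get $-\bar t^{\,3}-3A'\kappa\le0$. So by Lemma \ref{THETA}a),
\begin{equation}\label{BUDGET}
-\xi^3=6A\kappa-\bar t^{\,3}\le9A'\kappa\lle A'\|t\|^2/g.
\end{equation}

\medskip\noindent
Step 2: We record a Schwarz lemma. Let $\mathcal Z,\mathcal Z'$ be finite subsets of the unit disc of $\C_v$ containing $0$. Let $\phi$ be analytic on the bidisc with $|\phi|\le1$, vanishing to order $\ge a+b$ on $\mathcal Z\times\mathcal Z'$. Then its coefficient of $z^aw^b$ has absolute value at most
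\[\prod_{z\in\mathcal Z\setminus0}|z|^a\prod_{w\in\mathcal Z'\setminus0}|w|^b.\]
Indeed, let $p_1,p_2$ be the Blaschke products (for finite $v$, the monic polynomials) with zero sets $\mathcal Z,\mathcal Z'$. The sum of the residues of $\phi\,p_1(z)^{-a}p_2(w)^{-b}\frac{dz}z\frac{dw}w$ has absolute value at most $1$. Only the origin contributes, and its residue is the coefficient divided by $p_1'(0)^ap_2'(0)^b$.

\medskip\noindent
Step 3: We prove a). Let $D_1,\dots,D_r$ be the translates of $D$, let $\tilde D$ be their sum, and put $\Sigma=\bigcup D_i\times D_i$. Since $\rho rn\le A$, the class of $\xi$ remains ample after subtracting $\rho\tilde D\times X$, or $X\times\rho\tilde D$, or both. By Serre vanishing and the Koszul complex, for large $k$ the sections of $k\xi$ have arbitrary jets of order $<\rho k$ along $\Sigma$. As the first $\ell_i$ we take the coefficients of $z_P^az_Q^b$, for $(P,Q)\in\Sigma$ and $a+b<\rho k$, ordered by $a+b$. We complete the list with evaluations from Step 1.

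At finite places $\xi$ has a frame of constant norm on $U_P\times U_Q$. At $\infty$ we shrink both discs to radius $1/N$. There the curvature of $\bar t$ has a potential of size $O(\|t\|/N^2)$, by the Bergman kernel bound, so $\xi$ has a frame whose log-norm is $O(1)$. Metrize the cotangent line $\omega_P$ by $\|dz_P\|=1$. By Step 2, a coefficient at $(P,Q)\in D_i\times D_i$ has cost at most
\[k\big(4Ah/\nu+\langle tP,Q\rangle+O(1)\big)+a\beta_P+b\beta_Q+O((a+b)n\log N),\]
where
\[\beta_P=\widehat{\deg}\,\omega_P-\sum_v\sum_{P'\in D_i\setminus P}\gamma_P(P').\]
By \eqref{HODGE}, the $\bar\Delta$-height of $(P,P')$ is $2h/\nu-\langle P,P'\rangle$. It also equals $\sum_vG_v(P,P')$ if $P'\ne P$, and $-\widehat{\deg}\,\omega_P+\sum_vG_v^\circ(P,P)$ if $P'=P$. Summing over $P'\in D_i$ and using Lemma \ref{DISC}, we get
\[\beta_P\le\langle P,D_i\rangle+O(n\log N)=|D|^2/n+O(n\log N).\]
There are $\sim\rho^2k^2/2$ pairs $(a,b)$, and over them $\sum(a+b)\sim\rho^3k^3/3$. Lemma \ref{MORSE} now gives $\xi^3\le r\rho^2(3\langle tD,D\rangle+W)$, and a) follows from \eqref{BUDGET}.

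\medskip\noindent
Step 4: For b), remove the diagonal points from $\Sigma$. Given a section vanishing to order $a+b$ on the remaining points, multiply it by the $(a+b)$th power of the canonical section of $\bar\Delta$. The product vanishes to order $a+b$ on all of $D_i\times D_i$. By \eqref{HODGE}, the bundle $\bar\Delta$ has frames as in Step 3, so Step 2 applies to the product. By Lemma \ref{GREEN}, the bound for the cost increases by at most $(a+b)(2h/\nu-\langle P,Q\rangle+O(1))$. The sum of $\langle P,Q\rangle$ over distinct $P,Q\in D_i$ is $|D|^2-n|P|^2$, and b) follows as before.
\end{proof}

\section{Proof of Theorem \ref{UPPER}}
\noindent
The plan is to construct $t\in\EE$ that is positive definite on $J(\Q)\otimes\R$, yet nearly orthogonal to every modular correspondence, including the diagonal.

\subsection{A mollified winding element}
Call the $r$ diamond translates of $\infty$ the \textbf{narrow cusps}. They have width one and are Galois conjugate, while the cusp $0$ is rational. Their neighborhoods $\Im z>1/N$ are embedded in $X$ and disjoint. Let $L(f)=\int_\infty^0f$, which is $L(f,1)$ for a newform. Define $P_m\in S$ by $(f,P_m)=a_m(f)$.

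Put $c_e=\mu(e)$ for $e\le r$ prime to $N$. For $r<e\le2r$ prime to $N$, let $c_e$ be the constant that makes $\sum c_e=0$. Put $c_e=0$ otherwise. Since $r\ge N^\delta$, we have $c_e\ll1$. Define
\[\beta_l=\sum_{e\mid l}c_e,\qquad\MM=\sum_e\frac{c_e}e\sum_{km=e}\mu(k)\langle k\rangle T_m.\]
Thus $\beta_0=0$, $\beta_1=1$, and $\beta_l=0$ for $1<l\le r$ prime to $N$. The formula $T_mf=\sum_{ae=m}\sum_{b\bmod e}(\langle a\rangle f)(\frac{az+b}e)$ and M\"obius inversion give
\begin{equation}\label{SYMBOL}
L(\MM f)=\sum_e\frac{c_e}e\sum_{b\bmod e}\int_\infty^{b/e}f.
\end{equation}

A \textbf{principal part} $\phi$ assigns to each cusp a polynomial without constant term in the local parameter. Let $\phi_l$ be its coefficient of $q^l$ at $\infty$. Modular correspondences act on principal parts by pullback, and the computation behind \eqref{SYMBOL} gives
\begin{equation}\label{FORMAL}
\sum_l(\MM\phi)_l=\sum_l\beta_l\phi_l.
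\end{equation}
We write $q^m$ for the principal part that is $q^m$ at $\infty$ and $0$ elsewhere. For $(m,N)=1$ we have $T_mq=\langle m\rangle q^m$ and $T_mP_1=\langle m\rangle P_m$.

\begin{lemma}\label{MOMENT}
Let $C$ be modular with $\deg C\le N^5$, and put $\phi=Cq$. Then $\sum l|\phi_l|\le\deg C$, and
\[|a_1(CP_1)-\phi_1|+\Big|L(\MM CP_1)-\sum_l\beta_l\phi_l\Big|\lle\frac{\deg C}r.\]
\end{lemma}
\begin{proof}
Step 1: Let $(\Psi,\Omega)$ be $(q,P_1)$ or $(\MM q,\MM P_1)$. We have
\[\MM q=\sum_e\frac{c_e}e\langle e\rangle\sum_{m\mid e}\mu(e/m)q^m,\]
and at most $\#H\le N/r$ values of $e$ give the same cusp. So the coefficients $\Psi_{a,m}$ at the narrow cusps $a$ vanish for $m>N/2$, and
\begin{equation}\label{SIZE}
\max_a\sum_mm|\Psi_{a,m}|\lle N/r,\qquad\sum_{a,m}|\Psi_{a,m}|\lle1.
\end{equation}
Let $\psi(y)$ increase smoothly from $0$ at $1/N$ to $1$ at $2/N$, with $\psi'\ll N$. Put $\vartheta_m=\int\psi'(y)e^{-4\pi my}dy$, so that $\vartheta_m^{-1}=1+O(m/N)$. Let $\omega$ be the $(1,0)$-form equal to $\psi(\Im z)\sum_m\vartheta_m^{-1}\Psi_{a,m}\,d(q^m)$ near each narrow cusp $a$, and $0$ elsewhere. Its holomorphic projection is $\Omega$, so $\omega=\Omega+\partial w$, where $w$ is a constant multiple of $\int G_\infty(\cdot,Q)\,\bar\partial\omega(Q)$.

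By \eqref{SIZE}, $\bar\partial\omega$ has hyperbolic density $\lle1/r$. It is supported where $\log|j|\ll N$. By Lemma \ref{GREEN} we have $|G_\infty|\le G_\infty+O(B_\infty/\nu)$, so by \eqref{NORM} the hyperbolic integral of $|G_\infty(P,\cdot)|$ over that region is $O(\log N)$. Hence $|w|\lle1/r$. The interior gradient estimate in the upper half plane now gives, in the hyperbolic norm,
\begin{equation}\label{POINTWISE}
|C\Omega-C\omega|\lle(\deg C)/r\quad\text{everywhere.}
\end{equation}

\medskip\noindent
Step 2: The form $C\omega$ is a sum of terms $\gamma^*\omega$. Here $\gamma\in\mathrm{PGL}_2(\Q)^+$, taken modulo integer translations, expresses a branch of $C$ in the coordinate at a narrow cusp. Write $\gamma^{-1}\infty=-u'/u$ in lowest terms, so that $\Im\gamma z=\alpha_\gamma\Im z/|uz+u'|^2$. We claim that for fixed $u'/u$, with $k=\gcd(u,N)$,
\begin{equation}\label{SHEETS}
\sum_\gamma\alpha_\gamma\le\frac{\deg C}{\varphi(N/k)}\lle\frac kN\deg C.
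\end{equation}
Indeed, the sum times the width of the cusp $-u'/u$ is the multiplicity of this cusp in the pullback by $C$ of the sum of the narrow cusps. That divisor has degree $r\deg C$. It is invariant under Galois and the diamond operators, which together act transitively on the cusps with a given $k$. These cusps have total width at least $r\varphi(N/k)$, which proves the claim. The case $u=0$ gives $\sum l|\phi_l|\le\deg C$.

\medskip\noindent
Step 3: Take $\Psi=q$, and compute $a_1(C\Omega)$ on the line $\Im z=1$ using \eqref{POINTWISE}. A term with $u\ne0$ is $O(\alpha_\gamma/|uz+u'|^2)$ and vanishes unless $|uz+u'|^2\le N^6$. By \eqref{SHEETS} these terms total $\lle(\deg C)/N$. There are at most $\deg C$ terms with $u=0$, and each is $d\ee(\gamma z)+O(1/N)$. This proves the estimate for $a_1(CP_1)$.

\medskip\noindent
Step 4: Take $\Psi=\MM q$ and integrate along the imaginary axis. Outside $N^{-20}\le\Im z\le N^{20}$ both $C\Omega$ and $C\omega$ are exponentially small. So \eqref{POINTWISE} lets us replace $C\Omega$ by $C\omega$.

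If $uu'\ne0$, then $\gamma$ maps the axis to a semicircle of diameter $\alpha_\gamma/|uu'|$. By \eqref{SIZE} its contribution is $\lle N\alpha_\gamma/(r|uu'|)$, and it vanishes unless $|uu'|\le N^6$. By \eqref{SHEETS} these terms total $\lle(\deg C)/r$.

In the other terms, at most $2\deg C$ in number, the image is a vertical line. Each contributes, up to sign and an error $\lle1/r$, the value of $\Psi_a$ at the foot of the line. The divisor $C(0)$ is rational and the narrow cusps are conjugate, so at most $(\deg C)/r$ terms with $u'=0$ belong to each narrow cusp. By \eqref{SIZE} they total $\lle(\deg C)/r$. The terms with $u=0$ give $\sum_l(C\MM q)_l$. Since $C\MM=\MM C$, we conclude by \eqref{FORMAL}.
\end{proof}

\begin{lemma}\label{SIEVE}
For $f\in S$ we have $|L(\MM f)|^2\lle R\|f\|^2$.
\end{lemma}
\begin{proof}
Splitting the integral at $i/\sqrt N$ and applying Cauchy--Schwarz to the expansions at $\infty$ and $0$ gives $|L(f)|\lle\|f\|$. Since $T_m$ has operator norm at most $\tau(m)\sqrt m$, we get $|L(\MM f)|^2\lle r\|f\|^2$. Pulling back to $X_1(N)$ multiplies $\|f\|^2$ by at most $N/r$. So it remains to show that $|L(\MM f)|\lle\|f\|$ with the norm taken on $X_1(N)$.

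Write \eqref{SYMBOL} as $\sum\lambda_e\int_\infty^{b/e}f$, summed over reduced fractions $b/e\in\Q/\Z$. Here $e\le N/2$, $(e,N)=1$ and $|\lambda_e|\lle1/e$, and $\sum\lambda_e\ee(lb/e)=\beta_l$. Cut each path at the heights $1$ and $1/(Ne)$. The top parts give $\sum\beta_la_l(f)e^{-2\pi l}/l\ll\|f\|$.

For the middle parts fix $y\in[N^{-2},1]$. Write each value $(f/dz)(b/e+iy)$ as a smooth radial average over the disc of radius $y/2$. The weighted sum of all these values is then the integral of $f/dz$ against a kernel $K_y$ on $\C/\Z$. As $\beta_0=0$, Parseval's identity gives
\[\|K_y\|_2^2\ll y^{-1}\sum_{l\ne0}|\beta_l|^2(1+|l|y)^{-2}\lle y^{-2}.\]
We must omit the fractions with $y<1/(Ne)$. Their discs meet no other disc, so omitting them decreases $\|K_y\|_2$. If $z$ lies in a remaining disc, the nonzero vectors of $\Z z+\Z$ have length at least $\min(1/(2e),ey/2)\ge1/(2N)$. So only $O(1)$ pairs $(u,u')\equiv(0,1)\pmod N$ have $|uz+u'|^2\le3$. Thus the union of the remaining discs maps to $X_1(N)$ with bounded multiplicity. By Cauchy--Schwarz, the middle parts total $\lle\|f\|\int_{N^{-2}}^1dy/y\lle\|f\|$.

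For the bottom parts, let $a_l^{(e)}$ be the coefficients of $f$ at the cusp $b/e$, which depends only on $e$. In the coordinate at this cusp, scaled to width one, the point $b/e+i/(Ne)$ becomes $(i-b')/e$, where $Nbb'\equiv1\pmod e$. Summing over $b$ gives a Ramanujan sum, so the bottom parts total at most
\[\sum_{e,l}|\lambda_e|\gcd(e,l)\,|a_l^{(e)}|\exp(-2\pi l/e)/l.\]
Now $\sum_{e,l}\lambda_e^2\gcd(e,l)^2\exp(-2\pi l/e)/l\lle1$. Also $\sum_{e,l}|a_l^{(e)}|^2\exp(-2\pi l/e)/l\le\|f\|^2$, as this is the mass of $f$ on disjoint embedded cusp neighborhoods. Apply Cauchy--Schwarz once more.
\end{proof}

\subsection{The endomorphism}
\begin{prop}\label{ENDO}
There is $t\in\EE$ such that
\begin{enumerate}
\item[a)] $|\tr(tC)|\lle N\deg C$ for all modular $C$ with $\deg C\le g$;
\item[b)] $\|t\|^2\lle gR$;
\item[c)] $|y|^2\lle\langle ty,y\rangle$ for all $y\in J(\Q)$.
\end{enumerate}
\end{prop}
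\begin{proof}
For $m\mid N$ let $U_m$ be the modular correspondence of degree $m$ with $a_l(U_mf)=a_{lm}(f)$. Its operator norm is at most $m$. Put
\[\Lambda(f)=\sum_{k\mid N}\frac{\mu(k)}kL(\MM U_kf).\]
Define $t_1\in\EE$ by $\tr(t_1s)=g\Re\big(a_1(sP_1)-\Lambda(sP_1)\big)$ for all $s\in\EE$, and put
\[t=\sum_{m\mid N}m^{-2}U_m^*t_1U_m.\]

a) Let $C$ be modular with $\deg C\le N^4$, and put $\phi=Cq$. Since $(U_k\phi)_l=k\phi_{kl}$, Lemma \ref{MOMENT} shows that $\Lambda(CP_1)$ equals $\sum_{(l,N)=1}\beta_l\phi_l$, up to an error $\lle(\deg C)/r$. The term $l=1$ is $\phi_1$, the terms $1<l\le r$ vanish, and the rest total $\lle(\deg C)/r$. So $|\tr(t_1C)|\lle g(\deg C)/r\lle N\deg C$. Apply this to $U_mCU_m^*$.

b) By Lemma \ref{RS}, the projection of $P_1$ to each $S_f$ has squared norm $\lle1/g$. As $s\in\EE$ preserves each $S_f$, we get $\|sP_1\|^2\lle\|s\|^2/g$. Also $|a_1(f)|\ll\|f\|$. So Lemma \ref{SIEVE} gives $|\tr(t_1s)|^2\lle gR\|s\|^2$, which proves b).

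c) Define $\Phi\in\EE$ by $\tr(s\Phi)=\langle sy,y\rangle$. It is self-adjoint and positive semidefinite, with trace $|y|^2$. By Kato's theorem \cite[Cor. 14.3]{Ka04}, the abelian variety attached to a newform $f$ with $L(f,1)\ne0$ has finitely many rational points. So $\Phi$ vanishes on $S_f$ for such $f$. On every other $S_f$ the functional $\Lambda$ vanishes. As $U_m^*P_1=P_m$, this leaves
\[\langle ty,y\rangle=\tr(t\Phi)=g\sum_{m\mid N}m^{-2}(\Phi P_m,P_m).\]
Diagonalize $\Phi$ in each $S_f$ and apply the second inequality of Lemma \ref{RS}.
\end{proof}

\subsection{Completion of the proof}
Let $t$ be as in Proposition \ref{ENDO}, and fix a small $\epsilon>0$. Since $gR\lle N^2$, Proposition \ref{AMPLE} shows that both classes $A\FF\pm[t]$ are ample for $A=N^{1+\epsilon}$. Apply Proposition \ref{KEY}a) to $-t$, with $A'=A$ and $\rho=N^{-\epsilon}/n$. The class of $D$ is rational, so by Proposition \ref{ENDO}c) the term $2\rho n|D|^2$ of $W$ is at most $\langle tD,D\rangle$. Hence
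\[|D|^2\lle\langle tD,D\rangle\lle n^2\Big(\frac{Ah}\nu+1\Big)+\frac{AR}{r\rho^2}\ll N^{3\epsilon}\frac{n^2}r(h+NR).\]
As $\epsilon$ is arbitrary, Theorem \ref{UPPER} follows. \qed

\section{Proof of Theorem \ref{LOWER}}
\noindent
We apply Proposition \ref{KEY}b) with
\[\rho=\min\Big(\frac12,\frac1{1000n\theta}\Big),\qquad A=N^{1+\delta/2}+\rho rn,\qquad A'=2g.\]
The class $A\FF+[1]$ is ample by Lemma \ref{FIXED} and Proposition \ref{AMPLE}, since $\|1\|=\sqrt g\le N$. The class $A'\FF-[1]=(2g-1)\FF+\Delta$ is ample because $(g-1)\FF+\Delta$ is nef. From $\nu\ge rN$, $n\le rN^{-\delta}$ and $n\le\theta r$ we get
\[\frac{nA}\nu\le N^{-\delta/2}+\frac n{1000\theta N}\le\frac1{500}.\]
In particular $A\le A'$. Since $n\log N=o(\theta h)$, we find that $W\le nh/20$. By Lemma \ref{THETA}b) and the hypotheses, $n|P|^2-|D|^2\ge nh/8$. So Proposition \ref{KEY}b) gives $r\rho^2nh\lle g\lle rN$, and thus
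\[h\lle\frac N{n\rho^2}\ll N(1+n\theta^2).\]
Since $h\ge N^{1+\delta}$, the term $1$ may be dropped. \qed

\section{Complements}

\subsection{Comparison to prior work}
The positivity argument of \S2 goes back to Elkies and to Hindry and Silverman \cite{HS99}. Its conclusion is a form of Runge's method; compare \cite{BP11}. The winding element and its Hecke translates are the tools of \cite{Me96,Pa99}, and VanderKam \cite{Va00} studied their independence by analytic means. Mollifying central values is a standard technique. Where those proofs of boundedness use a formal immersion at a small prime, which costs an exponential factor, ours uses heights.

Gonality is used to turn linear equivalences of Hecke translates into equalities in \cite{DKSS23,DS25}. Correspondences commuting with a Hecke operator were studied by Clozel and Ullmo \cite{CU03}. Divisors on $X\times X$ were brought to bear on heights by Mumford \cite{Mu65} and Vojta \cite{Vo91}, and Proposition \ref{AMPLE} follows Vojta in using adjunction. Step 1 of Proposition \ref{KEY} is a form of Zhang's inequality on successive minima \cite{Zh95}. Step 2 is a Schwarz lemma for Cartesian products, of a kind familiar in transcendence theory.

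A polynomial bound is claimed in the preprint \cite{Wa17}. The later literature \cite{CP18,DS25,Bo26} treats the problem as open, and we make no use of that claim.

\subsection{The truth about $\Exp(d)$?}
We expect that $\Exp(d)\le d^{1+o(1)}$, but we have not proved it. When $H=\{\pm1\}$, Theorems \ref{HEIGHT} and \ref{UPPER} already give $|D|^2\lle(d/N)nh$ throughout the range $d\le N^{1-\delta}$. The loss is then in Theorem \ref{LOWER}, which for $M=1$ rules out this much cancellation only when $d\le N^{3/4-\delta}$. Our constants are also ineffective as written, because Lemma \ref{RS} uses Siegel's theorem.

\end{document}
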